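\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\GL}{GL}

\title[Roughly transitive graphs of polynomial growth]{A counterexample to the polynomial growth theorem for roughly transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{roughly transitive} if any vertex can be sent to any other by a quasi-isometry whose constants do not depend on the two vertices. A metric space is \emph{homogeneous} if its isometry group is transitive.

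Every graph that is quasi-isometric to a homogeneous space is roughly transitive, and Benjamini asked whether there are any other infinite examples.

We construct such examples with polynomial growth of every real exponent $\alpha>2$. In particular, the theorems of Gromov and Trofimov on polynomial growth do not extend to roughly transitive graphs. We also obtain proper geodesic spaces of finite dimension that are uniformly bi-Lipschitz homogeneous but are not manifolds.
\end{abstract}
\maketitle

\section{Introduction}

A map $f\colon Y\to Y'$ between metric spaces is a \emph{$K$-quasi-isometry} if
\[
K^{-1}d(y,z)-K\le d(f(y),f(z))\le Kd(y,z)+K
\]
for all $y,z\in Y$, and every point of $Y'$ is within distance $K$ of $f(Y)$. A connected graph $G$ is \emph{roughly transitive} if there is a $K$ such that for any two vertices $u$ and $v$, some $K$-quasi-isometry $G\to G$ sends $u$ to $v$. We say that $G$ has \emph{growth exponent} $\alpha$ if there are $c,C>0$ with
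\[
cr^\alpha\le|\Ball_G(v,r)|\le Cr^\alpha\qquad\text{for all } v\in V(G) \text{ and } r\ge1 .
\]
For graphs that are transitive in the exact sense, polynomial growth is very restrictive. The following was proved for Cayley graphs by Gromov \cite{Gromov} and in general by Trofimov \cite{Trofimov}. The last assertion uses the formula of Bass and Guivarc'h, see \cite{Bass}.

\begin{theorem}[Gromov, Trofimov]\label{t:gromov}
Every connected, locally finite, vertex-transitive graph of polynomial growth is quasi-isometric to a finitely generated nilpotent group. In particular, it has an integer growth exponent.
\end{theorem}

Rough transitivity was introduced by Elek and Tardos \cite{ET}. The obvious way to obtain it is to take a graph that is quasi-isometric to a \emph{homogeneous} metric space, meaning one whose isometry group acts transitively. Benjamini \cite{BenCG,BenEG} asked whether this is the only way.

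\begin{prob}[Benjamini]\label{p:ben}
Is there an infinite roughly transitive graph that is not quasi-isometric to any homogeneous metric space?
\end{prob}

The corresponding question one step down, whether every connected, locally finite, vertex-transitive graph is quasi-isometric to a Cayley graph, was asked by Woess and answered in the negative by Eskin, Fisher and Whyte \cite{EFW}. By Theorem~\ref{t:gromov}, no counterexample to that question has polynomial growth.

In some respects roughly transitive graphs are known to behave like transitive ones. Elek and Tardos \cite{ET} showed that the amenable ones carry no non-constant harmonic Dirichlet functions. Benjamini, Finucane and Tessera \cite{BFT} showed that large finite vertex-transitive graphs whose order is polynomial in their diameter have tori as scaling limits. They also showed that uniformly roughly transitive graphs converge to a circle if the exponent of this polynomial is close enough to~$1$.

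To our knowledge Problem~\ref{p:ben} has remained open. We solve it with graphs of polynomial growth, which show at the same time that both conclusions of Theorem~\ref{t:gromov} fail for roughly transitive graphs.

\begin{theorem}\label{t:main}
For every real $\alpha>2$ there is a roughly transitive cubic graph with growth exponent $\alpha$ that is not quasi-isometric, or even coarsely equivalent, to any homogeneous metric space.
\end{theorem}

No local compactness is required of the homogeneous space in this statement.

There is a continuous counterpart. By the solution of Hilbert's fifth problem and a theorem of Berestovski\u{\i} \cite{Ber}, every homogeneous proper geodesic space of finite dimension is a sub-Finsler manifold; see \cite{LD15}. Call a space \emph{uniformly bi-Lipschitz homogeneous} if there is a $K$ such that any point can be sent to any other by a $K$-bi-Lipschitz homeomorphism. Le Donne \cite{LD11a,LD11b} studied how much of Berestovski\u{\i}'s theorem survives for geodesic metrics on manifolds when isometries are replaced by bi-Lipschitz maps. Our graphs show that the manifold structure itself does not survive.

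\begin{theorem}\label{t:cone}
For every real $\alpha>2$ there is a uniformly bi-Lipschitz homogeneous, proper, geodesic metric space of Hausdorff dimension $\alpha$ that is not a topological manifold.
\end{theorem}

Our method has a parallel in the non-reconstructible trees of Bowler, Erde, Heinig, Lehner and Pitz \cite{BEHLP1}; see also \cite{BEHLP2}. They too need one approximate isomorphism for every vertex, and no exact one. They colour certain leaves and \emph{promise} that later stages will treat all leaves of one colour alike, so that every colour-preserving map extends through the rest of the construction. We borrow this terminology for a similar principle, in which coloured leaves correspond to coloured points of a surface, and the attaching of trees to branched covers.

Three ingredients have precedents. Towers of branched covers of cube complexes were used by Kleiner and Schioppa \cite{KS} to build spaces with Poincar\'e inequalities, in the tradition of Laakso \cite{Laakso}. Moving a point by homeomorphisms with shrinking supports is a standard route to topological homogeneity; see Jakobsche \cite{Jak} for homogeneous inverse limits of manifolds. Piecewise unimodular maps of the plane, which preserve the denominators of rational points, were studied by Greenberg \cite{Greenberg}.

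Our construction needs $\alpha>2$, and leaves the following open.

\begin{prob}
Is there a roughly transitive graph whose growth exponent lies strictly between $1$ and $2$? Is every roughly transitive graph with growth exponent $2$ quasi-isometric to $\Z^2$?
\end{prob}

Section~\ref{s:sketch} describes the example informally. In Section~\ref{s:promise} we define the surfaces and show that maps which respect the promises can be lifted. Section~\ref{s:construction} establishes rough transitivity and the growth rate, and Section~\ref{s:cone} completes the proofs of Theorems~\ref{t:main} and~\ref{t:cone}.

Throughout, $\N$ contains $0$, and $\R^2$ carries the maximum norm.

\section{Sketch of the construction}\label{s:sketch}

Consider a surface tiled by squares, with eight squares around every vertex, and cut each square into $m\times m$ smaller ones. The new vertices lie in only four squares. To make them look like the old vertices, we pass to a double cover branched at all of them. Now there are again eight squares around every vertex, and we can repeat. Each round divides the side length by $m$ and multiplies the number of squares by $2m^2$, which leads to the growth exponent $2+\log 2/\log m$.

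We index the surfaces from fine to coarse, so that we have a tower
\[
X=S_0\to S_1\to S_2\to\cdots .
\]
Our graph will essentially be the adjacency graph of the squares of $X$.

On the coarse surface $S_n$ we mark in advance all points at which one of the finer covers will branch, and we colour each by the round in which this happens. The promise is that the finer covers branch nowhere else, and branch in the same way at all points of one colour. It follows that every colour-preserving homeomorphism of $S_n$ supported in a disc lifts to $X$. The lift distorts lengths no more than the original map, however many rounds lie in between.

The coloured points are very dense when $n$ is large, so it is not obvious that useful maps of this kind exist. However, the colour of a point depends only on the denominator of its coordinates, and so it is preserved by every map that is piecewise affine over the integers. We shall find such a map that exchanges two given adjacent squares and is an isometry near them.

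To send a square $x$ of $X$ to another square $y$, we start at a level so coarse that $x$ and $y$ are close, and use a few exchanges to bring $x$ into the same coarse square as $y$. We then descend one level and do the same. The number of levels is unbounded, and each of them distorts lengths by a constant factor. These factors do not multiply, because each level acts only inside a region onto which all the previous levels have mapped isometrically.

Finally, $X$ has handles of every size, so its asymptotic cones are not manifolds. This rules out a homogeneous model.

\section{Covers with respect to promises}\label{s:promise}

Fix $\theta\in(0,1]$, and put $L_n=2^{\lfloor n/\theta\rfloor}$ and $M=2^{\lceil 1/\theta\rceil}$. Then $L_0=1$, and for all $n\in\N$,
\begin{equation}\label{e:scales}
L_{n+1}/L_n\in\{2,\dots,M\}\qquad\text{and}\qquad L_n^\theta\le 2^n\le 2L_n^\theta .
\end{equation}
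The \emph{colour} of a point $p\in\Z^2\setminus\{0\}$ is the largest $j$ with $p\in L_j\Z^2$. The origin has colour $\infty$. Let $A$ be the vector space over $\Z/2\Z$ with basis $\{e_j\colon j\in\N\cup\{\infty\}\}$, and let $F_n$ be the span of $e_0,\dots,e_{n-1}$.

The group $H_1(\R^2\setminus\Z^2)$ is free abelian on small loops around the points of $\Z^2$. Sending the loop around each point of colour $j$ to $e_j$ defines a homomorphism onto $A$, and hence a connected regular cover of $\R^2\setminus\Z^2$ with deck group $A$. Over a small punctured disc around a point of colour $j$, every component of this cover is a twofold cover with stabiliser $\{0,e_j\}$. We fill in the puncture of each such component. The result is a connected surface $X$ with an action of $A$ and a branched covering $\rho\colon X\to\R^2$. Note that $e_j$ fixes every point of $X$ that lies over a point of colour $j$.

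Let $S_n=X/F_n$, so that $S_0=X$, and factor $\rho$ as
\[
X\xrightarrow{\ \pi_n\ }S_n\xrightarrow{\ \rho_n\ }\R^2 .
\]
The map $\rho_n$ is a regular branched cover with group $A/F_n$. It is branched exactly over $L_n\Z^2$, with local degree $2$. The square grid with vertex set $L_n\Z^2$ therefore lifts to a tiling of $S_n$ by closed squares of side $L_n$, with eight squares around every vertex. We call these squares the \emph{tiles} of $S_n$. Each tile is mapped homeomorphically onto a square of the grid. Two tiles are \emph{adjacent} if they share an edge. The tiles of $X$ are called \emph{cells}, and for a cell $x$ we write $Q_n(x)$ for the tile of $S_n$ that contains $\pi_n(x)$.

A path in $S_n$ is \emph{polygonal} if its projection to $\R^2$ consists of finitely many straight segments, and its \emph{length} is the length of that projection. The distance between two points is the infimum of the lengths of the polygonal paths joining them. All the projections in the tower preserve lengths, and so do not increase distances.

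\begin{lemma}\label{l:tiles}
The following hold for every $n\in\N$.
\begin{enumerate}[label={\upshape(S\arabic*)}]
\item\label{S1} For every open ball of radius $L_n/2$ in $S_n$ there is a vertex $v$ such that all tiles meeting the ball are among the eight tiles around $v$.
\item\label{S2} At most $2M^2$ tiles of $S_n$ lie over a given tile of $S_{n+1}$, and they form a connected set with respect to adjacency.
\item\label{S3} For every tile $Q$ of $S_n$, the set $\pi_n^{-1}(Q)$ consists of $2^nL_n^2$ cells and has diameter at most $4L_n$ in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{S1}, take a tile containing the centre of the ball, and let $v$ be a corner of this tile nearest to the centre. Every point of the ball is joined to $v$ by a path of length less than $L_n$. Such a path projects into the open square of side $2L_n$ centred at $\rho_n(v)$. The component of the preimage of this square that contains $v$ meets only the eight tiles around $v$.

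For \ref{S2}, cut a tile of $S_{n+1}$ into at most $M^2$ squares of side $L_n$. Each has two lifts to $S_n$, and adjacencies between the squares lift. As $L_{n+1}\ge 2L_n$, some corner $c$ of these squares is interior to the tile. The point $\rho_{n+1}(c)$ has colour $n$, so the double cover $S_n\to S_{n+1}$ is branched at $c$. Walking once around $c$ thus leads from one lift of a square to the other.

For \ref{S3}, note that $Q$ consists of $L_n^2$ unit squares, each of which has $|F_n|=2^n$ lifts. We bound the diameter by induction, the case $n=0$ being clear. Take two points of $X$ over one tile of $S_{n+1}$, and let $c$ be as above. By lifting straight segments we can move each of them, along a path of length at most $L_{n+1}$, to a point over $c$. Since $c$ has only one preimage in $S_n$, the two new points lie over a common tile of $S_n$. The original points are therefore at distance at most $2L_{n+1}+4L_n\le4L_{n+1}$.
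\end{proof}

We now record on $S_n$ what the finer surfaces will do.

\begin{defn}[Promise point]
A point $z\in S_n$ is a \emph{promise point of colour $j$} if $\rho_n(z)$ is a point of $\Z^2$ of colour $j$, and $j<n$.
\end{defn}

Thus $\pi_n$ is a regular branched cover with group $F_n$, it is branched exactly over the promise points, and its monodromy around a promise point of colour $j$ is $e_j$.

\begin{defn}[Promise-respecting homeomorphism]
A homeomorphism of $S_n$ is \emph{promise-respecting} if, for every $j<n$, it maps the set of promise points of colour $j$ onto itself.
\end{defn}

The next proposition plays the part that the promise closure plays in \cite{BEHLP1}.

\begin{prop}\label{p:lift}
Let $D\subseteq S_n$ be a closed disc with no promise point on its boundary. Let $g$ be a promise-respecting homeomorphism of $S_n$ that is the identity outside the interior of $D$. Then there is a homeomorphism $\hat g$ of $X$ that satisfies $\pi_n\circ\hat g=g\circ\pi_n$ and is the identity outside $\pi_n^{-1}(D)$.
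\end{prop}

\begin{proof}
Let $D^*$ be obtained from $D$ by deleting its finitely many promise points. Over $D^*$ the map $\pi_n$ is a possibly disconnected regular cover with group $F_n$. Let $\mu\colon H_1(D^*)\to F_n$ be its monodromy. The group $H_1(D^*)$ is generated by small loops around the promise points. The map $g$ permutes their classes up to sign, and it preserves colours. Hence $\mu\circ g_*=\mu$.

Fix $b\in\partial D$. Given $z\in\pi_n^{-1}(D^*)$, choose a path $\gamma$ in $D^*$ from $b$ to $\pi_n(z)$. Let $\tilde b$ be the first point of the lift of $\gamma$ that ends at $z$, and let $\hat g(z)$ be the last point of the lift of $g\circ\gamma$ that starts at $\tilde b$.

Suppose that another path $\gamma'$ gives the first point $\tilde b'$. Then the loop $\gamma'\gamma^{-1}$ lifts to a path from $\tilde b'$ to $\tilde b$. Since $\mu\circ g_*=\mu$, so does its image under $g$, which means that $\gamma$ and $\gamma'$ give the same value of $\hat g(z)$. Thus $\hat g$ is a well-defined continuous lift of $g$ over $D^*$, and the same construction for $g^{-1}$ gives its inverse. Choosing $\gamma$ inside $\partial D$ shows that $\hat g$ is the identity over $\partial D$, so we can extend it by the identity outside $\pi_n^{-1}(D)$.

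The points of $X$ over a promise point $w$ correspond to the components of the preimage of a small punctured disc around $w$. The map $\hat g$ takes these components to those over a punctured disc around $g(w)$. It therefore extends to a homeomorphism of $X$.
\end{proof}

\section{The construction}\label{s:construction}

In this section we show that any cell of $X$ can be moved to any other with bounded distortion, and we derive our graphs from $X$.

\subsection{Preliminary definitions and half-turns}

All homeomorphisms in this section, and their inverses, take polygonal paths to polygonal paths. This property passes from $g$ to the lift $\hat g$ of Proposition~\ref{p:lift}.

\begin{defn}[Distortion]
Such a homeomorphism has \emph{distortion at most $K$ on a set $U$} if it multiplies the length of every polygonal path in $U$ by a factor between $K^{-1}$ and $K$. If $U$ is the whole surface, we do not mention it.
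\end{defn}

A homeomorphism of distortion at most $K$ is $K$-bi-Lipschitz. Since paths can be subdivided, it suffices to check the distortion on each member of an open cover. Since $\pi_n$ preserves lengths, a bound for the distortion of $g$ on $U$ is also a bound for that of $\hat g$ on $\pi_n^{-1}(U)$.

\begin{lemma}[Half-turn]\label{l:turn}
There is an absolute constant $K\ge1$ with the following property. Let $Q$ and $Q'$ be adjacent tiles of $S_n$, and let $D$ be the closed $(L_n/3)$-neighbourhood of $Q\cup Q'$. Then $D$ is a disc with no promise point on its boundary, and $S_n$ has a promise-respecting homeomorphism $g$ such that
\begin{itemize}
\item $g$ is the identity outside the interior of $D$,
\item $g$ has distortion at most $K$, and
\item $g$ maps $Q$ isometrically onto $Q'$, and it maps the open $(L_n/4)$-neighbourhood of $Q$ onto that of $Q'$ with distortion $1$.
\end{itemize}
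\end{lemma}

\begin{proof}
Rescale so that tiles have side $1$. Call a map of $\R^2$ \emph{unimodular} if it has the form $z\mapsto Bz+t$ with $B\in\GL_2(\Z)$ and $t\in\Z^2$. Such maps form a group.

\emph{The disc.} The set $P=Q\cup Q'$ projects homeomorphically onto a $2\times1$ rectangle, so its boundary has six distinct vertices and six distinct edges. Along each of these edges, $D$ contains a $1\times\frac13$ \emph{strip} of the neighbouring tile. At each of the four corners of $P$, one of the eight surrounding tiles belongs to $P$ and two contain strips. Each of the other five contributes a \emph{small square} of side $\frac13$ at that vertex. In the same way there are four small squares at each of the two remaining vertices. See Figure~\ref{f:disc}.

The closed $\frac13$-neighbourhoods of distinct vertices are disjoint, so the $6$ strips and $28$ small squares are joined in a single cycle and do not meet otherwise. They form an annulus around $P$. Its points at distance $r\in[0,\frac13]$ from $P$ form a simple closed curve $C_r$, which has length $1$ in each strip and $2r$ in each small square. Thus $C_r$ has length $6+56r$, and $D$ is a disc bounded by $C_{1/3}$.

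The projection of any point of $C_{1/3}$ has a coordinate congruent to $\pm\frac13$ modulo $1$. Promise points have dyadic coordinates, since $L_n$ is a power of $2$. So none of them lies on $\partial D$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.4]
\foreach \a in {0,1}{
 \draw[fill=black!12] (\a+0.03,1) rectangle (\a+0.97,1.33);
 \draw[fill=black!12] (\a+0.03,0) rectangle (\a+0.97,-0.33);
}
\draw[fill=black!12] (0,0) rectangle (-0.33,1);
\draw[fill=black!12] (2,0) rectangle (2.33,1);
\draw[thick] (0,0) rectangle (2,1);
\draw[thick] (1,0)--(1,1);
\node at (0.5,0.5) {$Q$};
\node at (1.5,0.5) {$Q'$};
\foreach \a in {-0.2,2.2}{\foreach \b in {-0.2,1.2}{\node at (\a,\b) {$5$};}}
\node at (1,1.5) {$4$};
\node at (1,-0.5) {$4$};
\end{tikzpicture}
\caption{The two tiles and the six strips of $D$. The numbers count the small squares that lie between consecutive strips.}
\label{f:disc}
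\end{figure}

\emph{Coordinates.} Orient the curves $C_r$ coherently. Give a point of $C_r$ the coordinates $(s,r)$, where $s$ is the arc length along $C_r$ from a fixed short side of one strip, taken modulo $6+56r$. Cut every small square into two triangles along the diagonal from its vertex in $P$. We call the strips and the triangles \emph{pieces}.

After an isometry of the plane that preserves $\Z^2$, the projection of a strip is $\{(u,r)\colon 0\le u\le1,\ 0\le r\le\frac13\}$, and that of a triangle is $\{(u,r)\colon 0\le u\le r\le\frac13\}$. If $a$ strips and $b$ triangles precede a piece, then on this piece $s$ equals $a+br$ plus one of $u$, $1-u$ and $r-u$. Hence, on each piece, $(s,r)$ is the composition of $\rho_n$ with a unimodular map.

\emph{The map.} Let $g$ be the rotation through the angle $\pi$ on $P$, and the identity outside $D$. On the annulus put
\[
g(s,r)=(s+\tau(r),r),\qquad\text{where}\quad
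\tau(r)=\begin{cases}3+28r&\text{if }0\le r\le\frac14,\\[2pt]40-120r&\text{if }\frac14\le r\le\frac13.\end{cases}
\]
We have $\tau(0)=3$, which agrees with the rotation of $P$. Both formulae give $\tau(\frac14)=10$, and $\tau(\frac13)=0$. So $g$ is a homeomorphism.

For $r\le\frac14$, the map $g$ turns $C_r$ through half its length. The cyclic sequence of pieces is symmetric under the rotation of $P$. So in this range $g$ maps each piece isometrically to the opposite one, and $g$ is a length-preserving involution of the $\frac14$-neighbourhood of $P$. As it exchanges $Q$ and $Q'$, the third item follows.

In the coordinates of any two pieces, $g$ has the form
\[
(s,r)\mapsto\bigl(s+\tau(r)-k(6+56r),\,r\bigr)\qquad\text{with }k\in\{-1,0,1\},
\]
which is unimodular for either formula for $\tau$. Thus $D$ is a union of finitely many polygons, on each of which $\rho_n\circ g=T\circ\rho_n$ for some unimodular map $T$. Up to isometries of the plane, this finite list of maps does not depend on $n$, $Q$ or $Q'$. This gives the constant $K$.

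\emph{The promises.} In the original scale, each $T$ has its matrix in $\GL_2(\Z)$ and its translation part in $L_n\Z^2$. It therefore maps $L_j\Z^2$ onto itself for every $j\le n$. For $j<n$, the promise points of colour $j$ are exactly the points over $L_j\Z^2\setminus L_{j+1}\Z^2$. So $g$ is promise-respecting.
\end{proof}

For a tile $Q$ of $S_n$, consider the open set
\[
U(Q)=\{z\in X\colon d(\pi_n(z),Q)<L_n/4\}.
\]

\begin{lemma}\label{l:chain}
Let $P_0,\dots,P_t$ be tiles of $S_n$, with consecutive ones adjacent. Then $X$ has a homeomorphism $h$ such that
\begin{enumerate}[label={\upshape(H\arabic*)}]
\item\label{H1} $h$ has distortion at most $K^t$,
\item\label{H2} $h$ maps $U(P_0)$ onto $U(P_t)$ with distortion $1$,
\item\label{H3} $h$ maps every cell over $P_0$ onto a cell over $P_t$, and
\item\label{H4} $h$ fixes every $z$ with $d(\pi_n(z),P_0\cup\dots\cup P_t)>L_n/3$.
\end{enumerate}
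\end{lemma}

\begin{proof}
For $t=0$ take the identity. For $t=1$, lift the half-turn of Lemma~\ref{l:turn} by Proposition~\ref{p:lift}. Only \ref{H3} needs comment. The half-turn maps the open unit squares of $P_0$ onto those of $P_1$, and the cells are the closures of the components of their preimages. For larger $t$, compose $t$ such lifts.
\end{proof}

\subsection{The recursive construction}

Put $\Lambda=K^{2M^2}$. Our aim is the following.

\begin{theorem}\label{t:move}
For any two cells $x$ and $y$, some homeomorphism of $X$ of distortion at most $\Lambda$ maps $x$ onto $y$.
\end{theorem}

Choose $N$ such that the centres of $x$ and $y$ are at distance less than $L_N/2$, and write $U_n=U(Q_n(y))$. For $n=N,N-1,\dots,0$ we shall construct a homeomorphism $f_n$ of $X$ such that
\begin{enumerate}[label={\upshape($\dagger$\arabic*)}]
\item\label{d1} $f_n(x)$ is a cell that lies over $Q_n(y)$,
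\item\label{d2} $f_n$ has distortion $1$ on $f_n^{-1}(U_n)$, and
\item\label{d3} $f_n$ has distortion at most $\Lambda$.
\end{enumerate}
Since $Q_0(y)=y$, the map $f_0$ then proves Theorem~\ref{t:move}.

\subsection{The construction yields roughly transitive graphs of every growth exponent $\alpha>2$}\label{ss:graphs}

Let $G_0$ be the $4$-regular graph whose vertices are the cells of $X$, two of them being joined if they are adjacent. Identify each cell with its centre. Then
\begin{equation}\label{e:qi}
d_X\le d_{G_0}\le 8d_X+4 .
\end{equation}
The first inequality is clear. For the second, cut a path of length $\ell$ into at most $2\ell+1$ parts of length less than $\frac12$. By \ref{S1}, any cells containing the two ends of one part are at distance at most $4$ in $G_0$. So $G_0$ is quasi-isometric to $X$, and by Theorem~\ref{t:move} it is roughly transitive.

By \ref{S1}, \ref{S3} and \eqref{e:qi}, every cell $x$ satisfies
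\begin{align*}
|\Ball_{G_0}(x,r)|&\le 8\cdot2^nL_n^2&&\text{if } r<L_n/2,\\
|\Ball_{G_0}(x,r)|&\ge 2^nL_n^2&&\text{if } r\ge 32L_n+4 .
\end{align*}
Together with \eqref{e:scales}, this shows that $G_0$ has growth exponent $2+\theta$.

Now let $\alpha>2$, and write $\alpha=2+\theta+m$ with $\theta\in(0,1]$ and $m\in\N$. The Cartesian product of $G_0$ with the grid $\Z^m$ is roughly transitive, is regular of degree $4+2m$, and has growth exponent $\alpha$. Replace each of its vertices by a cycle of length $4+2m$, attaching one of the old edges to each vertex of the cycle. Call the resulting cubic graph $G$. Contracting the cycles is a quasi-isometry with fibres of constant size. So $G$ is roughly transitive, has growth exponent $\alpha$, and is quasi-isometric to $X\times\R^m$.

\subsection{The base case}

By \ref{S1}, the tiles $Q_N(x)$ and $Q_N(y)$ lie around a common vertex. They are therefore joined by a chain of adjacent tiles with at most $4\le 2M^2$ steps. Let $f_N$ be the map that Lemma~\ref{l:chain} provides for this chain. Properties \ref{d1}, \ref{d2} and \ref{d3} follow from \ref{H3}, \ref{H2} and \ref{H1} respectively.

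\subsection{The inductive step: construction}

Suppose that $f_n$ has been constructed for some $n\ge1$. By \ref{d1}, the tiles $Q_{n-1}(f_n(x))$ and $Q_{n-1}(y)$ of $S_{n-1}$ both lie over $Q_n(y)$. By \ref{S2} there is a chain of adjacent tiles
\[
Q_{n-1}(f_n(x))=P_0,\ P_1,\ \dots,\ P_t=Q_{n-1}(y)
\]
with $t\le2M^2$, all of which lie over $Q_n(y)$. Let $h$ be the map that Lemma~\ref{l:chain} provides for this chain, and put $f_{n-1}=h\circ f_n$.

\subsection{The inductive step: verification}

\begin{claim}
The map $f_{n-1}$ satisfies \ref{d1} and \ref{d2}.
\end{claim}

\begin{proof}
Property \ref{d1} follows from \ref{H3}. By \ref{H2} we have
\[
f_{n-1}^{-1}(U_{n-1})=f_n^{-1}(U(P_0)).
\]
Since $P_0$ lies over $Q_n(y)$ and projections do not increase distances, $U(P_0)\subseteq U_n$. So $f_n$ has distortion $1$ on the displayed set, and by \ref{H2} the map $h$ has distortion $1$ on its image.
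\end{proof}

\begin{claim}
The map $f_{n-1}$ satisfies \ref{d3}.
\end{claim}

\begin{proof}
The set $W=\{z\in X\colon d(\pi_n(z),Q_n(y))\le L_n/6\}$ is closed and is contained in $U_n$. All the $P_i$ lie over $Q_n(y)$, and $L_{n-1}/3\le L_n/6$. So by \ref{H4}, the map $h$ is the identity outside $W$.

The open sets $f_n^{-1}(U_n)$ and $X\setminus f_n^{-1}(W)$ cover $X$. On the first, $f_n$ has distortion $1$ by \ref{d2}, so $f_{n-1}$ has distortion at most $K^t\le\Lambda$ by \ref{H1}. On the second, $f_{n-1}$ agrees with $f_n$, whose distortion is at most $\Lambda$.
\end{proof}

This completes the recursion, and with it the proof of Theorem~\ref{t:move}.

\section{The graphs have no homogeneous model}\label{s:cone}

As in Gromov's proof of Theorem~\ref{t:gromov}, we pass to a scaling limit and apply the solution of Hilbert's fifth problem. We use it in the following form; see \cite{MZ} and the accounts in \cite{Gromov,LD15}.

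\begin{theorem}[Gleason, Montgomery and Zippin]\label{t:gmz}
Every homogeneous metric space that is proper, connected, locally connected and of finite topological dimension is a topological manifold.
\end{theorem}

We first exhibit handles of all sizes in $X$. Fix a point $o\in X$ over the origin.

\begin{lemma}\label{l:handle}
For every $n\in\N$ there are a loop $\beta_n$ of length $2L_n$ in $X$, lying within distance $2L_n$ of $o$, and a $(4/L_n)$-Lipschitz map $\varphi_n\colon X\to\R/\Z$, such that $\varphi_n\circ\beta_n$ has degree $\pm1$.
\end{lemma}

\begin{proof}
The points $p=(L_n,0)$, $q=(L_n,L_n)$ and $p'=(0,L_n)$ all have colour $n$. Let $\lambda$ be a lift to $X$ of the straight segment from $p'$ to $q$ that starts within distance $L_n$ of $o$. Both ends of $\lambda$ are fixed by $e_n$. So $\lambda$ followed by the reverse of $e_n\lambda$ is a loop, which we take as $\beta_n$.

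For $w\in\R^2$ let $\delta(w)$ be the distance from $w$ to the segment $pq$, and consider the annulus
\[
R=\{w\in\R^2\colon L_n/4\le\delta(w)\le L_n/2\}.
\]
It contains no point of $L_n\Z^2$, and the only such points that it surrounds are $p$ and $q$. The monodromy of $\rho_n$ around $R$ is thus $e_n+e_n=0$. Hence $\rho_n^{-1}(R)$ is a disjoint union of copies of $R$, which $A/F_n$ permutes freely.

The segment from $p'$ to $q$ crosses $R$ exactly once. Let $\tilde R$ be the copy of $R$ crossed by $\pi_n\circ\lambda$. Then the projection of $e_n\lambda$ crosses $e_n\tilde R$ and misses $\tilde R$. Put
\[
\varphi_n(z)=\begin{cases}4\delta(\rho(z))/L_n \bmod 1&\text{if }\pi_n(z)\in\tilde R,\\0&\text{otherwise.}\end{cases}
\]
The first expression vanishes over the boundary of $\tilde R$, so $\varphi_n$ is continuous and $(4/L_n)$-Lipschitz. It winds once around $\R/\Z$ along $\lambda$, and it is constant along $e_n\lambda$.
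\end{proof}

Fix a non-principal ultrafilter $\omega$ on $\N$. For a metric space $Y$ with a base point, let $\Cone(Y)$ be the $\omega$-ultralimit of the pointed spaces $(Y,d/L_k)$. We use the following standard facts about such asymptotic cones; see \cite{DK}.
\begin{itemize}
\item Cones are complete, and the cone of a connected graph is geodesic.
\item A sequence of $K'$-quasi-isometries $Y\to Y'$, the $k$th of which sends the base point to within $O(L_k)$ of the base point, induces a $K'$-bi-Lipschitz homeomorphism $\Cone(Y)\to\Cone(Y')$. If the maps are isometries, then so is the induced map.
\end{itemize}
In particular, the cone of a homogeneous space is homogeneous, and the cone of a roughly transitive graph is uniformly bi-Lipschitz homogeneous.

\begin{proof}[Proof of Theorem~\ref{t:cone}]
Let $G$ be the graph from Section~\ref{ss:graphs}. By the facts above, $\Cone(G)$ is complete, geodesic and uniformly bi-Lipschitz homogeneous.

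Take finitely many points in a ball of radius $r$ in $\Cone(G)$, with pairwise distances greater than $\varepsilon$, where $\varepsilon\le r$. For $\omega$-almost all $k$ they give disjoint balls of radius $\varepsilon L_k/2$ inside a ball of radius $2rL_k$ in $G$. So their number is $O((r/\varepsilon)^\alpha)$. It follows that $\Cone(G)$ is proper and has Hausdorff dimension at most $\alpha$.

Conversely, suppose that finitely many open balls of radii $r_i$ cover the closed unit ball around the base point. For $\omega$-almost all $k$, the corresponding balls of radii $r_iL_k$ cover the ball of radius $L_k$ in $G$, since otherwise a limit of uncovered vertices would be uncovered. The growth bounds now give $\sum_i r_i^\alpha\ge c/C$. As the unit ball is compact, its $\alpha$-dimensional Hausdorff measure is positive. So the Hausdorff dimension is exactly $\alpha$.

Finally, $\Cone(G)$ is homeomorphic to $\Cone(X)\times\R^m$. Fix $j\in\N$, and parametrise the loops of Lemma~\ref{l:handle} by $\R/\Z$ with constant speed. In the space $(X,d/L_k)$, for $k\ge j$, the loop $\beta_{k-j}$ is $2^{1-j}$-Lipschitz and lies within distance $2^{1-j}$ of $o$. The map $\varphi_{k-j}$ is $4M^j$-Lipschitz on this space. In the limit we obtain a loop $\beta$ within distance $2^{1-j}$ of the base point of $\Cone(X)$, and a continuous map $\varphi\colon\Cone(X)\to\R/\Z$.

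The maps $\varphi_{k-j}\circ\beta_{k-j}$ are $8$-Lipschitz, so they converge to $\varphi\circ\beta$ uniformly along $\omega$. Hence $\varphi\circ\beta$ has degree $\pm1$, and $\beta$ is not null-homotopic in $\Cone(X)$. Since $j$ was arbitrary, every neighbourhood of the base point of $\Cone(X)\times\R^m$ contains a loop that is not null-homotopic in the whole space. So $\Cone(G)$ is not a manifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We saw in Section~\ref{ss:graphs} that $G$ is cubic and roughly transitive, and has growth exponent $\alpha$. Suppose that $G$ is quasi-isometric to a homogeneous space $Y$. Then $\Cone(Y)$ is homogeneous and bi-Lipschitz equivalent to $\Cone(G)$. It is therefore proper, connected and locally connected, and its topological dimension is at most its Hausdorff dimension $\alpha$. By Theorem~\ref{t:gmz} it is a manifold, whereas $\Cone(G)$ is not. This is a contradiction.

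Now suppose only that $G$ is coarsely equivalent to a homogeneous space $Y$. This means that there are maps $a\colon G\to Y$ and $b\colon Y\to G$, each sending pairs at bounded distance to pairs at uniformly bounded distance, such that $a\circ b$ and $b\circ a$ are at bounded distance from the identity. Choose $r$ such that $d(a(u),a(v))\le r$ for all edges $uv$ of $G$, and $d(a(b(y)),y)\le r$ for all $y\in Y$. Let $H$ be the graph on $Y$ in which distinct points are joined if their distance is at most $r$.

The graph $H$ is connected. Both $a\colon G\to H$ and $b\colon H\to G$ are Lipschitz, and their compositions are still at bounded distance from the identity. So $G$ is quasi-isometric to $H$. But isometries of $Y$ are automorphisms of $H$, so $H$ is homogeneous, contrary to the first part of the proof.
\end{proof}

\end{document}
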